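\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Ob}{\overline{\Omega}}
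\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Wall-crossing for deformed Dirac operators on monopole moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Moore, Royston and Van den Bleeken predicted where the deformed Dirac operators on moduli spaces of monopoles fail to be Fredholm, and that their $L^2$-indices jump there according to the Kontsevich--Soibelman wall-crossing formula. We determine the Fredholm locus for every compact simple gauge group and every charge. We prove the wall-crossing formula for a generalised index, which equals the $L^2$-index whenever the operator is Fredholm. We also compute the generalised index of the undeformed operators. This determines the $L^2$-index of every Fredholm operator in the family. The method is to let the deformation vary along one direction in space, and to add a Callias-type potential in the other two.
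\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a compact, simple, simply connected Lie group, with maximal torus $T$. For a regular element $X\in\kt$ and a magnetic charge $m$, the framed $G$-monopoles on $\R^3$ form a complete hyperk\"ahler manifold $M_m$, on which $T$ acts. An element $Y\in\kt$ induces a vector field $v^Y$, and hence a deformed Dirac operator
\[
D^Y = D-\ii\,c(v^Y).
\]
Fixing a weight $e$ of $T$ and removing the centre of mass gives an operator $D_\gamma$, for $\gamma=(m,e)$. Its $L^2$-kernel models the BPS states of charge $\gamma$ in weakly coupled $\mathcal N=2$ super Yang--Mills theory \cite{GKPY,MRV1}.

From this interpretation, Moore, Royston and Van den Bleeken \cite{MRV1,MRV2} derived conjectures on the dependence of $D_\gamma$ on $(X,Y)$. The operator should fail to be Fredholm on the walls of marginal stability, where $\gamma$ can decay into other charges with nonzero kernels. Across such a wall, its index should jump according to the formula of Kontsevich and Soibelman \cite{KS}.

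Earlier evidence comes from cases where the metric is explicit. Pope \cite{Pope} found the kernel on Taub--NUT space, which is the simplest case for $\SU(3)$. Stern and Yi \cite{SY} computed the index for monopoles with distinct fundamental constituents. For general charges, Brennan, Moore and Royston \cite{BMR} gave a physical derivation of the primitive wall-crossing formula in one asymptotic region. As far as we know, neither conjecture had been proved in general. The situation is summarised in Table \ref{table}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
 & Explicit metrics & Arbitrary $G$ and $m$\\
\hline
Fredholm locus & \cite{Pope,SY,MRV1} & Theorem \ref{thm Fredholm}\\
\hline
Jumps of the index & \cite{Pope,SY,MRV1} & Theorem \ref{thm WC}\\
\hline
Value of the index & \cite{Pope,SY} & Theorem \ref{thm initial}, Corollary \ref{cor formula}\\
\hline
\end{tabular}
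\caption{Results on the operators $D_\gamma$}\label{table}
\end{table}

Our method comes from the work of Hochs and Song \cite{HS} on proper actions. They combine a deformation along orbits, as in \cite{Braverman}, with a Callias-type potential \cite{Callias} in the noncompact directions of the group. The resulting index can be computed on a slice, with the noncompact directions contributing a Bott element. We apply this to the proper action of $\R^3\times T$ on $M_m$. We cannot rescale the deformation as is done in \cite{Braverman,HS}, because the index depends on its size. Instead, we let $Y$ vary from a value $Y_-$ to a value $Y_+$ along one axis of $\R^3$, and use a Bott element in the other two directions. The index of the resulting operator has three properties.
\begin{enumerate}
\item It is homotopy invariant.
\item It is multiplicative under concatenation of paths from $Y_-$ to $Y_+$.
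\item For short paths, it reduces to the index of $D_\gamma$ on a slice, if $D_\gamma$ is Fredholm.
\end{enumerate}
Together, these give the wall-crossing formula. The idea of ordering BPS particles along an axis by varying a parameter appears in the physics literature \cite{CV,CCV}.

The analysis at infinity uses limit operators, as in \cite{LS}, and Taubes' methods for widely separated monopoles \cite{Taubes81,Taubes85}. Much finer asymptotics of the metric are known in certain regions \cite{Bielawski,KoS}, and have been announced everywhere for $\SU(2)$ \cite{FKS}. We only need convergence on compact sets, which we prove for all $G$.

Let us say what is not proved here. If $D_\gamma$ is not Fredholm, the wall-crossing formula contains a generalised index, just as the formula of Joyce and Song \cite{JS} contains generalised invariants when there are strictly semistable objects. We compute this generalised index, but do not express it in terms of $L^2$-kernels. Also, our formulas concern indices rather than kernels, and we do not treat singular monopoles.

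\section{Preliminaries}

We recall the facts on monopoles that we use, and define the operators $D_\gamma$. Further conventions are listed in Appendix \ref{app}.

\subsection{Moduli spaces of monopoles}

We use the invariant inner product on $\kg$ for which long roots have squared length $2$. A \emph{magnetic charge} is a nonzero sum $m=\sum_\alpha k_\alpha\alpha^\vee$ of simple coroots, with integers $k_\alpha\ge0$. We write $|m|=\sum k_\alpha$. Let $P_m\to\R^3\setminus\{0\}$ be the $T$-bundle induced by $m$ from the Hopf bundle. With its $\SU(2)$-invariant connection and the Higgs field $-m/2|x|$, this is the \emph{Dirac monopole}.

For a connection and Higgs field $\bA=(A,\Phi)$, let $\nabla$ be the covariant derivative, with $\ad\Phi$ as a fourth component. Let $H^1$ be the corresponding Sobolev space. Fix $X$ in the open positive Weyl chamber. The space $M_m=M_m(X)$ consists of the solutions of
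\[
B(\bA):=F_A-*d_A\Phi=0
\]
that are $H^1$-perturbations of a pair equal to $X$ plus the Dirac monopole near infinity. Solutions are taken modulo gauge transformations $g$ with $\nabla g\in H^1$ and $g-1\in L^6$. Let $\cD$ be the linearisation of $B$, combined with the Coulomb gauge condition. The following facts are standard; see \cite{AH,JT,Jarvis,Mendizabal,Weinberg} and the summary in \cite{MRV1}.

\begin{enumerate}
\item[(M1)] The space $M_m$ is a nonempty, connected, complete hyperk\"ahler manifold of dimension $4|m|$. Its tangent spaces are the $L^2$-kernels of $\cD$, with $1/2\pi$ times the $L^2$-metric, and the complex structures $I_1,I_2,I_3$ act pointwise. One has $\int|d_A\Phi|^2=2\pi(m,X)$.
\item[(M2)] A nonflat solution of finite energy whose Higgs field tends to the adjoint orbit of $X$ defines a point of some $M_m$, up to a choice of framing in $T$. Outside a ball, it has a gauge in which $\Phi$ is $\kt$-valued and the off-diagonal part of $A$ decays exponentially. The diagonal part differs from $X$ plus the Dirac monopole by a term $O(|x|^{-2})$ with no radial component. Corresponding bounds hold for derivatives.
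\item[(M3)] The group $T$ acts by changing framings, and commutes with the action by $\R^3\rtimes\SU(2)$. These actions are isometric. The group $\R^3\times T$ preserves the K\"ahler forms $\omega_1,\omega_2,\omega_3$, and $\SU(2)$ rotates them. The field $v^X=(d_A\Phi,0)$ is parallel, the fields $I_iv^X$ generate the translations, and $(v^X,v^H)=(m,H)$ for $H\in\kt$. There is an isometry $M_m=\R^3\times N_m$. For a simple root $\alpha$, the slice $N_{\alpha^\vee}$ is a circle, on which $T$ acts via $\alpha$.
\end{enumerate}

The bounds in (M2) are uniform on compact subsets of $M_m$, and also hold for derivatives with respect to the point of $M_m$. Indeed, the off-diagonal parts of such derivatives satisfy linear equations with a mass term and exponentially decaying sources. Up to gauge, their diagonal parts are $L^2$-solutions of the flat Abelian equations with such sources.

\subsection{Deformed Dirac operators}

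The spinor bundle of $M_m$ is a graded tensor product $S=S_{\R^4}\otimes S_0$. The first factor corresponds to the parallel fields $v^X$ and $I_iv^X$. A section $u$ has \emph{electric charge} $e$ if $\cL_{v^H}u=\ii\langle e,H\rangle u$ for all $H\in\kt$. A pair $\gamma=(m,e)$ is called a \emph{charge}. Its \emph{slope} is
\[
\nu_\gamma(X,Y)=\frac{\langle e,X\rangle-(m,Y)}{(m,X)}.
\]
On sections of electric charge $e$, the operator $D^Y$ is the sum of three anticommuting terms. These are the Dirac operator on $\R^3$, the term $\ii\,\nu_\gamma c(v^X)$, and a self-adjoint operator
\[
D_\gamma=D_\gamma(X,Y)\quad\text{on}\quad L^2(N_m,S_0)_e,
\]
which differentiates in the directions orthogonal to $v^X$. Thus
\begin{equation}\label{eq square}
(D^Y)^2=-\Delta_{\R^3}+(m,X)\nu_\gamma^2+D_\gamma^2.
\end{equation}
Up to the sign convention for $e$, this $D_\gamma$ is the operator on the strongly centred moduli space studied in \cite{MRV1,MRV2}. Adding $sX$ to $Y$ leaves $D_\gamma$ unchanged, and subtracts $s$ from all slopes.

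\begin{definition}
A charge $\gamma$ is \emph{populated} at $(X,Y)$ if $\ker D_\gamma\neq0$. It is \emph{active} if in addition $\nu_\gamma=0$. If $D_\gamma$ is Fredholm, then
\[
\Omega(\gamma)=\Omega(\gamma;X,Y)\in\Z[y,y^{-1}]
\]
is the character of its $\SU(2)$-equivariant index at $\mathrm{diag}(y,y^{-1})$.
\end{definition}

For $m=\alpha^\vee$ simple, the populated charges are the $(\alpha^\vee,j\alpha)$ with $j\in\Z$. They have $\Omega=1$.

\subsection{The quantum torus}

For charges $\gamma=(m,e)$ and $\gamma'=(m',e')$, set
\[
\langle\gamma,\gamma'\rangle=\langle e',m\rangle-\langle e,m'\rangle.
\]
The \emph{quantum torus} is spanned over $\Q(y)$ by $1$ and symbols $x^\gamma$, with product
\begin{equation}\label{eq torus}
x^\gamma x^{\gamma'}=y^{\langle\gamma,\gamma'\rangle}x^{\gamma+\gamma'}.
\end{equation}
Let $\mathcal T_k$ be its quotient by the $x^\gamma$ with $|m|>k$. The convention with $-y$ in place of $y$ in \eqref{eq torus} differs from ours by a quadratic refinement.

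\section{The Fredholm property}

In this section, we find the pairs $(X,Y)$ for which $D_\gamma$ is Fredholm. The gluing and localisation results proved on the way are used in the rest of the paper.

\subsection{The Fredholm result}

\begin{theorem}[The Fredholm locus]\label{thm Fredholm}
The operator $D_\gamma(X,Y)$ fails to be Fredholm if and only if $\gamma$ is a sum of at least two charges that are populated at $(X,Y)$ and have equal slopes. For $(X,Y)$ in a compact set, and $|m|$ and $|\nu_\gamma|$ bounded, only finitely many charges are populated.
\end{theorem}

Two charges have equal slopes for all $(X,Y)$ only if they are proportional. So if $\gamma$ is primitive, then $D_\gamma$ is Fredholm outside a locally finite union of hypersurfaces.

\subsection{Widely separated monopoles}

\begin{lemma}\label{lem charts}
Consider pairs $\bA$ for which $\Phi$ is bounded in $L^\infty$, and $F_A$ and $d_A\Phi$ are bounded in $L^2\cap L^\infty$. The following statements hold uniformly.
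\begin{enumerate}
\item[(a)] If $B(\bA)$ is small in $L^{6/5}\cap L^2$, then there is a distinguished solution $\bA+a$ with $\|a\|_{H^1}=O(\|B(\bA)\|)$. It depends smoothly on $\bA$.
\item[(b)] If $\bA$ is a monopole, then a ball of fixed radius in $\ker\cD$ is a chart for $M_m$, in which the metric is equivalent to the Euclidean one. A monopole $\bA+a$ with $\|a\|_{H^1}$ small lies at distance $O(\|a\|_{H^1})$ from $\bA$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\cD\cD^*-\nabla^*\nabla$ is multiplication by $B(\bA)$, which is small in $L^{3/2}$. The Kato and Sobolev inequalities therefore give
\[
\|u\|_6\le C\|\nabla u\|_2\le C'\|\cD^*u\|_2.
\]
The Weitzenb\"ock formula for $\cD^*\cD$ gives $\|a\|_{H^1}\le C(\|\cD a\|_2+\|a\|_2)$. So $\cD^*(\cD\cD^*)^{-1}$ is a uniformly bounded right inverse $L^{6/5}\cap L^2\to H^1$. The quadratic term in $B$ is bounded from $H^1\times H^1$ to $L^{6/5}\cap L^2$. The contraction principle yields (a), and parametrises the small solutions in Coulomb gauge by a ball in $\ker\cD$.

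The same estimates bound the projection onto gauge directions on $H^1$. So every small $a$ can be put in Coulomb gauge. If $g$ relates two small perturbations $a$ and $a'$ in that gauge, then $\xi=g-1$ satisfies
\[
|\nabla^*\nabla\xi|\le C(|a|+|a'|)|\nabla\xi|.
\]
Hence $\|\nabla\xi\|_2^2\le C(\|a\|_3+\|a'\|_3)\|\nabla\xi\|_2^2$, and $\xi=0$.
\end{proof}

From now on, $X_n$ is a sequence converging to $X$.

\begin{lemma}\label{lem compact}
Let $p_n\in M_m(X_n)$. After passing to a subsequence, there are points $x_1,\dots,x_r\in\R^3$, depending on $n$, with the following properties. Their mutual distances tend to infinity. Translated by $-x_j$, the monopoles $p_n$ converge smoothly on compact sets, modulo gauge, to a monopole of some magnetic charge $m_j$ for $X$. One has $\sum m_j=m$.

Furthermore, where $d(x):=\min_j|x-x_j|$ exceeds a fixed constant, $\Phi$ is conjugate to a $\kt$-valued function $\varphi$ near $X$. In the resulting reduction to $T$, the off-diagonal part of $A$ and its derivatives are $O(e^{-cd})$.
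\end{lemma}

\begin{proof}
The energy is bounded, and $|\Phi|\le|X_n|$ by the maximum principle. So the scale-invariant energy of small balls is uniformly small. By Uhlenbeck's estimates, $E:=d_A\Phi$ and its derivatives are uniformly bounded. Fix a small $\eta>0$. The unit ball around a point with $|E|\ge\eta$ carries a definite amount of energy. So along a subsequence, all such points lie within bounded distance of finitely many diverging points $x_j$, at which we have nonflat limits.

For an invariant polynomial $f$ on $\kg$, we have $|\Delta f(\Phi)|\le C|E|^2$. If $|E|\le\eta$ on the ball of radius $\rho$ around $x$, then Green's formula gives
\begin{equation}\label{eq Green}
|f(\Phi(x))-f(X_n)|\le C(\eta^2\rho^2+\rho^{-1}).
\end{equation}
So $\Phi$ is close to the orbit of $X$ where $d$ is large.

In that region, let $E^\perp$ be the component of $E$ orthogonal to $\ker\ad\Phi$. The equation $\nabla^*\nabla E=O(|[E,E]|)$ implies
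\[
|\nabla^*\nabla E^\perp|\le C(|E|+|\nabla E|)\,|E^\perp|.
\]
The factor in brackets is small, and $-(\ad\Phi)^2$ is bounded below on $E^\perp$. Hence $\Delta|E^\perp|\ge c|E^\perp|$, and $E^\perp=O(e^{-cd})$ by comparison. The off-diagonal part $w$ of $A$ is determined by $E^\perp=[w,\Phi]$, so it has the stated decay.

The curvature $F^T$ of the diagonal part now satisfies $F^T-*d\varphi=O(e^{-cd})$. Thus $\varphi$ is bounded and harmonic up to such errors, so $|d\varphi|\le C/d$. By \eqref{eq Green}, $\varphi-X_n\to0$ uniformly as $d\to\infty$. So (M2) applies to the limits. Their charges are fluxes of the closed form $F^T/2\pi$, and therefore add up to $m$.
\end{proof}

We write points of $\R^3$ as $(t,z)\in\R\times\C$. The diagonal subgroup $\U(1)<\SU(2)$ acts by rotations about the $t$-axis.

\begin{proposition}\label{prop glue}
Let $m=m_1+\dots+m_r$, and let $x_1,\dots,x_r$ be points depending on $n$, whose mutual distances tend to infinity. There are $T$-equivariant open embeddings $\Gamma_n$, from an exhausting sequence of open subsets of
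\[
M_\infty:=M_{m_1}(X)\times\dots\times M_{m_r}(X)
\]
into $M_m(X_n)$, with the following properties.
\begin{enumerate}
\item[(a)] The pulled-back hyperk\"ahler structures converge smoothly on compact sets. The limit of $\Gamma_n(q)$ at $x_j$ is $q_j$. The vector $d\Gamma_n(w)$ differs by $o(1)$ in $L^2$ from the sum of the translated vectors $w_j$, cut off at a radius tending to infinity.
\item[(b)] Every sequence $p_n\in M_m(X_n)$ with limits of charges $m_j$ at the points $x_j$ has a subsequence of the form $\Gamma_n(q_n)$, with $q_n$ convergent.
\item[(c)] Suppose that the $x_j$ lie on the $t$-axis. If $r=1$, then $\Gamma_n$ is $\U(1)$-equivariant. If $r=2$ and $x_1$ lies below $x_2$, then there is a universal sign $\sigma$ such that for $y\in\U(1)$,
\[
y\cdot\Gamma_n(q_1,q_2)=\Gamma_n\bigl(y^{-\sigma m_2}\cdot(y\cdot q_1),\ y^{\sigma m_1}\cdot(y\cdot q_2)\bigr).
\]
Here $y^{m_j}\in T$ is the value of the cocharacter $m_j$.
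\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Let $L_n$ be the smallest distance between the $x_j$. Choose $\rho_n\to\infty$ so slowly that $\rho_n^3(L_n^{-1}+|X_n-X|)\to0$. Outside the balls $B(x_j,2\rho_n)$, take the tensor product of the translated bundles $P_{m_j}$. On it, add the diagonal parts of the $q_j$ from (M2), with the constant terms $X$ replaced by a single term $X_n$.

Choose a point $f_j$ in the fibre over $x_j$ of the product of the factors with $i\ne j$. Trivialise this product near $x_j$ by radial parallel transport of $f_j$. There our pair is the diagonal part of $q_j$ plus a $\kt$-valued field of size $O(L_n^{-1}+|X_n-X|)$. On $B(x_j,\rho_n)$, we use $q_j$. On the remaining annulus, we switch off the off-diagonal part of $q_j$ and switch on the additional field, using a radial cutoff function.

The resulting pair $\bA_n(q)$ satisfies $B(\bA_n(q))\to0$ in $L^{6/5}\cap L^2$. Let $\Gamma_n(q)$ be the solution given by Lemma \ref{lem charts}(a). The construction is $T$-equivariant. It commutes with rotations if these also act on the $x_j$ and $f_j$. The group $\U(1)$ acts on the fibres of $P_{m_j}$ over the two poles by the cocharacters $\pm m_j$. This gives (c).

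\emph{Proof of (a).} By (M2), all derivatives of $\bA_n(q)$ in $q$ are bounded in $H^1$, and those of $B(\bA_n(q))$ tend to zero. So the pulled-back structures are bounded in $C^\infty$, and the derivative of the correction term tends to zero. In the gauge of (M2), a tangent vector to $M_{m_j}$ is represented by $w_j+\nabla\xi_j$. Here $w_j\in\ker\cD$ is $O(|x|^{-2})$, and $\xi_j=O(|x|^{-1})$.

Let $\chi$ be a cutoff function at radius $\rho$. As $\rho\to\infty$, we have $\cD(\chi w_j)\to0$ in $L^{6/5}\cap L^2$, and $\nabla(\chi\xi_j)\to\nabla\xi_j$ in $L^2$. The uniform right inverse now gives the formula for $d\Gamma_n$. So the structures converge in $C^0$, and hence in $C^\infty$. Since dimensions agree, $\Gamma_n$ is a local diffeomorphism.

Suppose that $\Gamma_n(q_n)=\Gamma_n(q_n')$, with $q_n\to q$ and $q_n'\to q'$. The two representatives differ by a bounded amount in $H^1$. So for the gauge transformation $g_n$ between them, $g_n-1$ is bounded in $L^6$. Its limits at the $x_j$ then preserve framings, so $q=q'$. By Lemma \ref{lem charts}(b), $q_n=q_n'$ for large $n$. Thus $\Gamma_n$ is injective on any compact set, for large $n$.

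\emph{Proof of (b).} Frame the limits arbitrarily, to obtain $q\in M_\infty$. Consider the complement $U_n$ of balls of a large, fixed radius around the $x_j$. There both $p_n$ and $\bA_n(q)$ reduce to $T$. Let $F$ and $\psi$ be the differences of their diagonal curvatures and of their Higgs fields. These tend to zero near the boundary of $U_n$, and $F$ is closed with zero fluxes. Extend them to $\R^3$, keeping them small on the balls and keeping $F$ closed.

By Lemma \ref{lem compact} and dominated convergence, $F-*d\psi\to0$ in $L^{6/5}\cap L^2$. Also, $F$ and $d\psi$ lie in $L^2$, and $\psi$ vanishes at infinity. Solving the flat Abelian equation, we find that $F=db$, with $(b,\psi)\to0$ in $H^1$.

Since $U_n$ is simply connected, there is an isomorphism of $T$-bundles over $U_n$ under which the diagonal connections differ by $b$. We normalise it to preserve the framing. Near the $j$th boundary sphere, it differs from the gauge in which $p_n$ converges by a map tending to a constant in $T$. We absorb this constant into the framing of $q_j$. Then the gauges patch, and $p_n=\bA_n(q)+a_n$ with $a_n\to0$ in $H^1$. Now Lemma \ref{lem charts} and (a) imply (b).
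\end{proof}

Using (a), we identify the spinor bundles via $\Gamma_n$, equivariantly, so that the Dirac operators converge. By Lemma \ref{lem compact} and Proposition \ref{prop glue}, the fields $v^H$ and $\nabla v^H$ are bounded on $M_m$, locally uniformly in $X$.

\subsection{Localisation}

For an operator $\DD$, let $\lambda(\DD)$ be the infimum of $\|\DD u\|/\|u\|$ over compactly supported sections. Consider operators $\DD_n=D+W_n$ on $M_m(X_n)$, acting on spinors of electric charge $e$ with values in a fixed graded vector space. The endomorphisms $W_n$ are assumed to be odd, self-adjoint, continuous, $T$-invariant and uniformly bounded.

Any sequence of points has a subsequence $\Gamma_n(q_n)$ with $q_n$ convergent. In all cases below, $\Gamma_n^*W_n$ converges locally uniformly along a further subsequence. This gives a \emph{limit operator} on $M_\infty$. It acts on sections of electric charge $e$ for the diagonal action by $T$.

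\begin{lemma}\label{lem local}
Let $U_n\subset M_m(X_n)$ be $T$-invariant and open. Suppose that $\lambda\ge c$ for all limit operators along points $p_n\in U_n$. If $c'<c$ and $n$ is large, then $\|\DD_nu\|\ge c'\|u\|$ for all $u$ supported in $U_n$.
\end{lemma}

\begin{proof}
The manifolds are Ricci-flat, and their $T$-orbits have bounded diameters. By volume doubling, for large $\rho$ there are $T$-invariant Lipschitz functions $\chi_i$, with supports of diameter $O(\rho)$, such that $\sum\chi_i^2=1$ and $\sum|d\chi_i|^2\le C\rho^{-2}$. Then
\[
\sum_i\|\DD_n\chi_iu\|^2\le\|\DD_nu\|^2+C\rho^{-2}\|u\|^2.
\]
If the claim fails, we therefore find sections with supports of bounded diameter and $\|\DD_nu_n\|\le c''\|u_n\|$, for some $c''<c$. Pulling these back along $\Gamma_n$ gives a contradiction.
\end{proof}

The same proof applies to products of moduli spaces. It also applies to a pair of first order operators with bounded symbols in place of $\DD_n$.

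\begin{lemma}\label{lem excision}
Let $\Gamma_n^i$ be finitely many sequences of gluing maps, under which the images of compact sets are eventually disjoint. Let $\DD^i$ be the corresponding limit operators. Suppose that $\lambda\ge c>0$ for all limit operators along points that leave the images of all compact sets. Then for large $n$, the operators $\DD_n$ and $\DD^i$ are Fredholm, and
\[
\ind\DD_n=\sum_i\ind\DD^i.
\]
This holds $\U(1)$-equivariantly if all data are equivariant.
\end{lemma}

\begin{proof}
By Lemma \ref{lem local}, there are compact sets $K^i$ such that for large $n$, the operator $\DD_n$ is bounded below by $c/2$ outside their images. The same then holds for $\DD^i$ outside $K^i$. So all these operators have discrete spectrum in $(-c/2,c/2)$.

Let $u$ be a combination of eigenvectors with eigenvalues in $[-c/4,c/4]$. Let $\chi$ be a cutoff function with $|d\chi|\le\rho^{-1}$, vanishing on these compact sets. For a single eigenvector, we have
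\[
\tfrac c2\|\chi u\|\le\tfrac c4\|\chi u\|+\rho^{-1}\|u\|.
\]
So the eigenvectors are uniformly concentrated near these sets. By the Rellich lemma, their number is bounded, and every such $u$ is concentrated in the same way. Choose $0<a<c/4$ such that $\pm a$ is not an eigenvalue of any $\DD^i$. For large $n$, cutting off, transplanting and projecting is then a graded, equivariant isomorphism between the spectral subspaces for $[-a,a]$.
\end{proof}

\subsection{Spectral gaps}

Let $\lambda(\gamma)$ be the value of $\lambda(D^Y)$ on sections over $M_m$ of electric charge $e$. Since $M_m$ is scalar-flat, $\|\nabla u\|=\|Du\|$. Hence
\[
|\langle e,H\rangle|\,\|u\|=\|\cL_{v^H}u\|\le C|H|\bigl(\|Du\|+\|u\|\bigr).
\]
Therefore, locally uniformly in $(X,Y)$,
\begin{equation}\label{eq large e}
\lambda(\gamma)\ge c|e|-C.
\end{equation}

\begin{proposition}\label{prop gap}
One has $\lambda(\gamma)=0$ if and only if $\gamma$ is a sum of one or more active charges. Otherwise, $\lambda(\gamma)$ has a positive lower bound on a neighbourhood of $(X,Y)$.
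\end{proposition}

\noindent\emph{Proof of Theorem \ref{thm Fredholm} and Proposition \ref{prop gap}.}
The finiteness statement follows from \eqref{eq square} and \eqref{eq large e}. On $M_\infty$, the operator $D^Y$ is the graded sum of the operators on the factors. So on sections of electric charge $e$,
\begin{equation}\label{eq product}
\lambda(D^Y)^2=\min_{e_1+\dots+e_r=e}\ \sum_j\lambda(m_j,e_j)^2.
\end{equation}
The minimum exists by \eqref{eq large e}.

We use induction on $|m|$. If $\nu_\gamma\ne0$, then $\lambda(\gamma)>0$ and $\gamma$ is not a sum of active charges. For the theorem, we can add a multiple of $X$ to $Y$. So suppose that $\nu_\gamma=0$.

By \eqref{eq square}, $D_\gamma$ is Fredholm precisely if $D^Y$ is bounded below outside $\R^3\times K$, for a compact set $K\subset N_m$. A sequence as in Lemma \ref{lem compact} diverges in $N_m$ precisely if $r\ge2$. So $D_\gamma$ is Fredholm if \eqref{eq product} is positive whenever $r\ge2$, by Lemma \ref{lem local}. The converse follows by transplanting test sections along $\Gamma_n$. By induction, $D_\gamma$ therefore fails to be Fredholm exactly when $\gamma$ is a sum of at least two active charges.

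Now $\lambda(\gamma)=0$ precisely if $D_\gamma$ has a kernel or is not Fredholm. This completes the induction. The last claim of the proposition follows from Lemma \ref{lem local} and \eqref{eq product}, applied to sequences $(X_n,Y_n)\to(X,Y)$.
\hfill$\square$

\section{Wall-crossing}

We now describe how the index changes at the walls found in Theorem \ref{thm Fredholm}.

\subsection{The wall-crossing result}

\begin{theorem}[Wall-crossing]\label{thm WC}
There are rational functions $\Ob(\gamma)=\Ob(\gamma;X,Y)\in\Q(y)$ with the following properties.
\begin{enumerate}
\item[(a)] If $D_\gamma$ is Fredholm, then $\Ob(\gamma)=\Omega(\gamma)$.
\item[(b)] If $\gamma$ is not a sum of populated charges of slope $\nu_\gamma$, then $\Ob(\gamma)=0$.
\item[(c)] For $a<b$, the product
\begin{equation}\label{eq KS}
\prod_{a<s<b}\exp\Bigl(\sum_{\nu_\gamma=s}\frac{\Ob(\gamma)}{y-y^{-1}}\,x^\gamma\Bigr)\in\mathcal T_k,
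\end{equation}
with $s$ increasing from left to right, is locally constant on the open set of pairs $(X,Y)$ for which no populated charge with $|m|\le k$ has slope $a$ or $b$.
\end{enumerate}
\end{theorem}

Part (c) is the refined Kontsevich--Soibelman formula. In its simplest instance, only Fredholm indices occur.

\begin{corollary}\label{cor primitive}
Suppose that at $(X_0,Y_0)$, the only way to write $\gamma$ as a sum of at least two populated charges of equal slopes is $\gamma=\gamma_1+\gamma_2$, and that $\kappa:=\langle\gamma_1,\gamma_2\rangle\neq0$. Then near $(X_0,Y_0)$, the operator $D_\gamma$ is Fredholm where $\nu_{\gamma_1}\ne\nu_{\gamma_2}$, and
\[
\Omega(\gamma)\big|_{\nu_{\gamma_1}>\nu_{\gamma_2}}-\Omega(\gamma)\big|_{\nu_{\gamma_1}<\nu_{\gamma_2}}
=\frac{y^{\kappa}-y^{-\kappa}}{y-y^{-1}}\,\Omega(\gamma_1)\,\Omega(\gamma_2).
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm Fredholm}, $D_{\gamma_1}$ and $D_{\gamma_2}$ are Fredholm. By Proposition \ref{prop gap}, any decomposition of $\gamma$ into populated charges of nearly equal slopes at a nearby point refines to one at $(X_0,Y_0)$. So it is $\gamma_1+\gamma_2$. Now compare the coefficients of $x^\gamma$ in \eqref{eq KS} on the two sides, for a short interval $(a,b)$.
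\end{proof}

\subsection{A Callias-type deformation}

Fix $k$, and consider magnetic charges with $|m|\le k$. We call $Y$ \emph{regular} if no such charge is active at $(X,Y)$. By Proposition \ref{prop gap} and \eqref{eq large e}, this is an open condition on $(X,Y)$. It implies that $D^Y$ is bounded below on every $M_m$, uniformly in $e$.

Let $Y_-$ and $Y_+$ be regular. Let $h\colon\R\to\kt$ be continuous, and equal to $Y_\pm$ near $\pm\infty$. Write $h=\sum h_iH_i$ in terms of a basis of $\kt$. We view $v^{H_i}(p)$ as an $L^2$-section over $\R^3$. With $\Pi$ the orthogonal projection onto $\ker\cD$, set
\[
v^h(p):=\sum_i\Pi\bigl(h_i(t)\,v^{H_i}(p)\bigr).
\]
This vector field is bounded and $T\times\U(1)$-invariant. It equals $v^Y$ if $h$ is the constant $Y$. By Proposition \ref{prop glue}(a), the limit of $\Gamma_n^*v^h$ on the $j$th factor is the field associated to $\lim h(\cdot+t_j)$, where $x_j=(t_j,z_j)$.

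Next, we construct a potential for the $z$-direction. Choose a smooth, $\mathrm{Ad}$-invariant map $\pi\colon\kg\to\kt$ that is the identity on a neighbourhood of $X$ in $\kt$. For a monopole, write
\[
\frac1{2\pi}\Delta\bigl(\pi(\Phi)\bigr)=\sum_\alpha\mu_\alpha\alpha^\vee,
\qquad P_{\alpha,l}:=\int_{\R^3}z^l\mu_\alpha.
\]
In the setting of Lemma \ref{lem compact}, we have $\mu_\alpha=O(e^{-cd})$. The integral of $\sum\mu_\alpha\alpha^\vee$ over a ball of radius $\rho\le L_n/2$ around $x_j$ is a flux, and equals $m_j+O(e^{-c\rho})$. Consider the map
\[
P:=(P_{\alpha,l})_{1\le l\le k_\alpha}\colon M_m\to W:=\C^{|m|}.
\]
It is $T$-invariant and $\U(1)$-equivariant.

We say that a sequence \emph{escapes} if $R:=\max_j|z_j|\to\infty$. Let $\zeta_j$ be the limit of $z_j/R$ along a subsequence. Then, locally uniformly on $M_\infty$,
\begin{equation}\label{eq power}
R^{-l}\,\Gamma_n^*P_{\alpha,l}\to\sum_jk_\alpha(m_j)\,\zeta_j^l.
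\end{equation}
By Newton's identities, these power sums do not all vanish. If the $z_j$ stay bounded, we can take them to be zero. Then $\Gamma_n^*P_{\alpha,l}$ converges to the sum of the functions $P_{\alpha,l}$ on the factors.

A \emph{potential} is a bounded, continuous, $T$-invariant map $b$ from $M_m$ to a Hermitian vector space, with the following properties. It has subsequential limits along all sequences. Each limit along an escaping sequence has a coordinate that is a constant, bounded away from zero independently of the sequence. By \eqref{eq power}, an example is
\begin{equation}\label{eq b}
b(P):=\Bigl(\frac{P_{\alpha,l}}{(1+\|P\|)^l}\Bigr)_{\alpha,l},\qquad\|P\|:=\max|P_{\alpha,l}|^{1/l}.
\end{equation}
Unless stated otherwise, a potential is assumed to be equivariant, for a representation $W_b$ of $\U(1)$ without zero weights. Let $\hat c$ be the self-adjoint Clifford action on $\Lambda W_b$. On sections of $S\otimes\Lambda W_b$ of electric charge $e$, we consider
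\begin{equation}\label{eq wall}
\DD:=D-\ii\,c(v^h)+\eps\,\hat c(b).
\end{equation}

\begin{proposition}\label{prop wall}
For small $\eps>0$, the operator $\DD$ is Fredholm, and it is invertible if $|e|$ is large. The quotient
\[
a(\gamma):=\frac{\ind_{\U(1)}\DD}{\ch(\Lambda W_b)}\in\Q(y)
\]
depends only on $\gamma$ and $(X,Y_-,Y_+)$. It is locally constant in $(X,Y_-,Y_+)$.
\end{proposition}

\begin{proof}
Consider a limit operator along a divergent sequence. If the sequence escapes, then the constant coordinate of $b$ gives an invertible term that anticommutes with all other terms. So $\lambda\ge c\eps$. Otherwise $t_j\to\pm\infty$ for some $j$. The operator on that factor is $D^{Y_\pm}$, so $\lambda\ge c_0-\eps\|b\|_\infty$ for a constant $c_0>0$. Hence $\DD$ is Fredholm by Lemma \ref{lem local}. Invertibility for large $|e|$ follows from \eqref{eq large e}.

Changing $h$, $Y_\pm$ or $\eps$ gives a norm-continuous Fredholm family. Local constancy in $X$ is Lemma \ref{lem excision}, with $r=1$ and $x_1=0$. If $b'$ is another potential, then so is $b\oplus ub'$ for all $u\in[0,1]$. So the index for $b\oplus b'$ is the index for $b$ times $\ch(\Lambda W_{b'})$. By symmetry, $a(\gamma)$ is independent of $b$.
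\end{proof}

We obtain the element
\[
A(Y_-,Y_+):=1+\sum_\gamma a(\gamma)x^\gamma\in\mathcal T_k.
\]
Note that $A(Y,Y)=1$, because for constant $h$ the operator $\DD$ is invertible.

\subsection{Restriction to the slice}

Let $Y$ be arbitrary. By Theorem \ref{thm Fredholm}, $Y\pm\delta X$ is regular for small $\delta>0$.

\begin{proposition}\label{prop slice}
Let $a(\gamma)$ be the coefficients of $A(Y-\delta X,Y+\delta X)$, for small $\delta>0$. If $\gamma$ is not a sum of charges that are active at $(X,Y)$, then $a(\gamma)=0$. If $\nu_\gamma=0$ and $D_\gamma$ is Fredholm, then
\begin{equation}\label{eq slice}
a(\gamma)=\pm\frac{\Omega(\gamma)}{y-y^{-1}},
\end{equation}
with a universal sign.
\end{proposition}

\begin{proof}
Take $h=Y+\delta\eta X$, where $\eta$ increases from $-1$ to $1$. Then $\DD-D^Y=O(\delta+\eps)$. So the first claim follows from Proposition \ref{prop gap}.

For the second claim, let $(t_0,z_0)$ be the $\SU(2)$-equivariant coordinates on the factor $\R^3$ of $M_m$. Deform $v^h$ linearly to $v^Y+\delta\eta(t_0)v^X$. Replace $b$ by $z_0/(1+|z_0|)$, using the homotopy in the proof of Proposition \ref{prop wall}. These homotopies consist of Fredholm operators if $\eps\ll\delta\ll1$. Indeed, the limit operators with $r\ge2$ are close to those of $D^Y$, which are invertible because $D_\gamma$ is Fredholm. For $r=1$, the point $(t_0,z_0)$ stays within bounded distance of $x_1$, and we argue as in Proposition \ref{prop wall}.

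The resulting operator is a graded sum of three operators. The first is $D_\gamma$. The second is $c(\partial_t)\partial_t-\ii\,\delta\eta(t)c(v^X)$ on $\R$, which has index $\pm1$. The third is the Dirac operator on $\C$ coupled to the Bott element. Its index, divided by $\ch(\Lambda\C)$, is $\pm(y-y^{-1})^{-1}$.
\end{proof}

The character $\Omega(\gamma)$ is invariant under $y\mapsto y^{-1}$. From now on, we parametrise $\U(1)$ so that the sign in \eqref{eq slice} is positive.

\subsection{Multiplicativity}

\begin{proposition}\label{prop mult}
If $Y_-$, $Y_0$ and $Y_+$ are regular, then
\[
A(Y_-,Y_+)=A(Y_-,Y_0)\,A(Y_0,Y_+).
\]
\end{proposition}

\begin{proof}
Let $h_n$ pass from $Y_-$ to $Y_0$ near $t=-n$, and from $Y_0$ to $Y_+$ near $t=n$, along fixed profiles. For $m=m'+m''$, where one term may be zero, consider the gluing maps at the points $(-n,0)$ and $(n,0)$.

Suppose that a sequence leaves the images of all compact sets under these maps. By Proposition \ref{prop glue}(b), it either escapes, or has a point $x_j$ with both $|t_j+n|$ and $|t_j-n|$ tending to infinity. In the second case, one factor of the limit operator is $D^{Y_-}$, $D^{Y_0}$ or $D^{Y_+}$. So Lemma \ref{lem excision} applies.

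The limit operator on $M_{m'}\times M_{m''}$ has the potential $b(P'+P'')$. Here $P'$ and $P''$ consist of the functions $P_{\alpha,l}$ on the two factors, for $l\le k_\alpha(m)$. The proof of Proposition \ref{prop wall} applies to this product. So we may replace this potential by the direct sum of the potentials \eqref{eq b} for the factors. The operator then becomes a graded sum of two operators \eqref{eq wall}. By Proposition \ref{prop glue}(c), we conclude that
\begin{equation}\label{eq mult}
a(\gamma)=\sum_{\gamma'+\gamma''=\gamma}y^{\sigma'\langle\gamma',\gamma''\rangle}a'(\gamma')\,a''(\gamma''),
\end{equation}
where $a'$ and $a''$ are the coefficients of $A(Y_-,Y_0)$ and $A(Y_0,Y_+)$. The sign $\sigma'$ is independent of $G$ and of the charges.

To find $\sigma'$, take $G=\SU(3)$, $\gamma_1=(\alpha_1^\vee,0)$, $\gamma_2=(\alpha_2^\vee,\alpha_2)$ and $\gamma=\gamma_1+\gamma_2$. Then $\langle\gamma_1,\gamma_2\rangle=-1$. The slice $N_m$ is noncompact, complete and Ricci-flat, so it has infinite volume.

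At $Y=0$, we have $\nu_{\gamma_1}<\nu_{\gamma_2}$. By the Lichnerowicz formula, elements of $\ker D_\gamma$ have constant norm there, so $\Omega(\gamma)=0$. Using \eqref{eq slice} and \eqref{eq mult}, the computation in Corollary \ref{cor primitive} gives $\Omega(\gamma)=-\sigma'$ where $\nu_{\gamma_1}>\nu_{\gamma_2}$.

On the other hand, $v^Y$ is triholomorphic. So the exterior derivative of its dual one-form is anti-self-dual in the four directions on which $D_\gamma$ acts, and hence acts trivially on $S_0^+$. The Lichnerowicz formula then shows that $D_\gamma$ has no even kernel, for any $Y$. Thus $\Omega(\gamma)\le0$, and $\sigma'=1$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm WC}.}
For $s\in\R$, set
\[
A_s:=A\bigl(Y+(s-\delta)X,\ Y+(s+\delta)X\bigr),
\]
with $\delta>0$ small. By Proposition \ref{prop slice}, this only involves sums of populated charges of slope $s$. Define $\Ob$ by
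\[
\log A_s=\sum_{\nu_\gamma=s}\frac{\Ob(\gamma)}{y-y^{-1}}\,x^\gamma.
\]
This is independent of $k$, and (b) holds. If $D_\gamma$ is Fredholm, then by Theorem \ref{thm Fredholm} no product of terms of $A_s-1$ contributes to the coefficient of $x^\gamma$. So (a) follows from \eqref{eq slice}. By Proposition \ref{prop mult}, the product \eqref{eq KS} equals $A(Y+aX,Y+bX)$. So (c) follows from Proposition \ref{prop wall}.
\hfill$\square$

\section{Computing the index}

Theorem \ref{thm WC} determines the generalised index for all $Y$ once it is known for one $Y$. We compute it for $Y=0$, by identifying the kernel of a deformed operator with a ring of holomorphic functions.

\subsection{The index formula}

\begin{theorem}[Initial values]\label{thm initial}
If $\gamma=n(\alpha^\vee,j\alpha)$, for a simple root $\alpha$ and integers $n\ge1$ and $j$, then
\[
\Ob(\gamma;X,0)=\frac1n\,\frac{y-y^{-1}}{y^n-y^{-n}}.
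\]
For all other charges, $\Ob(\gamma;X,0)=0$.
\end{theorem}

These are the values that the Kontsevich--Soibelman formalism assigns to a spectrum with one state for each charge $(\alpha^\vee,j\alpha)$.

\begin{corollary}\label{cor formula}
Whenever $D_\gamma(X,Y)$ is Fredholm, its $\SU(2)$-equivariant $L^2$-index is obtained from the values in Theorem \ref{thm initial} by finitely many applications of the Kontsevich--Soibelman formula.
\end{corollary}

\begin{proof}
Consider the path $uY$, for $u\in[0,1]$. Near a given value of $u$, choose $a<\nu_\gamma<b$ as in Theorem \ref{thm WC}(c). The coefficient of $x^\gamma$ in \eqref{eq KS} is $\Ob(\gamma)/(y-y^{-1})$, plus a finite expression in generalised indices with smaller $|m|$. So the claim follows by induction on $|m|$, compactness of $[0,1]$, and Theorem \ref{thm WC}(a).
\end{proof}

\subsection{Reduction to slope zero}

For $Y=sX$, the operator $D^Y$ is the Dirac operator coupled to a flat connection. If $|m|\ge2$, then $N_m$ has infinite volume, so $\ker D_\gamma=0$ by the Lichnerowicz formula. Hence at $Y=0$, the populated charges are the $(\alpha^\vee,j\alpha)$, with slopes $j|\alpha|^2/2$. So $A_s$ only involves charges $(m,sm^*)$, where $m^*:=(m,\cdot)$ and $m$ is supported on the simple roots with $2s/|\alpha|^2\in\Z$.

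\begin{lemma}\label{lem shift}
For such $m$, the coefficient of $x^{(m,sm^*)}$ in $A_s$ equals the coefficient of $x^{(m,0)}$ in $A_0$.
\end{lemma}

\begin{proof}
The one-form $\theta$ dual to $v^X$ maps a variation $a$ of $A$ to $\frac1{2\pi}\int(F_A\wedge a)$. Its integral over a loop is therefore $2\pi$ times the instanton number of a bundle over $S^1\times S^3$. So if $s\in\Z$, then $\exp(\ii s\int\theta)$ is a well-defined function on $M_m$.

If $s\notin\Z$, then $m$ is supported on short simple roots. The moduli space for the subgroup generated by these roots is complete and of dimension $4|m|$, so it is all of $M_m$. Our inner product is $2/|\alpha|^2$ times the normalised one for that subgroup. So the function is again well-defined.

This function is $\SU(2)$-invariant, and has electric charge $sm^*$ by (M3). Multiplication by it intertwines the operators \eqref{eq wall} for $h$ and $h+sX$.
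\end{proof}

From now on, we fix $m$ and take $e=0$. At $Y=0$, all sums of active charges have electric charge zero. So \eqref{eq square}, \eqref{eq large e} and Proposition \ref{prop gap} imply that for small $|s|$,
\begin{equation}\label{eq small s}
\lambda(D^{sX})\ge c|s|,
\end{equation}
on every $M_{m'}$ with $|m'|\le|m|$, and for every electric charge.

\subsection{A K\"ahler potential}

Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis of $\R^3$, with $\epsilon_1$ along the $t$-axis. Let $\rho_i$ be the vector field on $M_m$ that generates rotations about $\epsilon_i$.

\begin{lemma}\label{lem rot}
In Proposition \ref{prop glue}, suppose that $X_n=X$, that $R:=\max|x_j|\to\infty$, and that $x_j/R\to\xi_j$. Then $\Gamma_n^*\rho_i/R$ converges smoothly on compact sets to the field that translates the $j$th factor with velocity $\epsilon_i\times\xi_j$.
\end{lemma}

\begin{proof}
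The rotation $g_n$ through the angle $u/R$ maps the monopole glued from $(x_j,f_j,q_j)$ to the one glued from $(g_nx_j,g_nf_j,g_nq_j)$. Here $g_nq_j\to q_j$, and $g_nx_j-x_j\to u\,\epsilon_i\times\xi_j$. The bundles $P_{m_j}$ are pulled back from the unit sphere, over which the points $f_j$ move by $o(1)$.

Moving $x_j$ by a bounded vector has the same effect as translating $q_j$ by that vector, up to $o(1)$ in $H^1$. Indeed, the radial gauges about the two centres differ by $\exp O(|x-x_j|^{-1})$, which tends to $1$ at the other points. So the flows of the Killing fields $\Gamma_n^*\rho_i/R$ converge to the stated translations, uniformly for $|u|\le1$. Since the metrics converge smoothly, so do these Killing fields.
\end{proof}

We choose signs so that $\omega_i$ restricts to a positive multiple of $*dx_i$ on $\R^3$. Then $z_0$ is holomorphic for $I_1$. Set $f_1:=\omega_1(\rho_2,\rho_3)$, define $f_2$ and $f_3$ cyclically, and put
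\[
K:=2f_1+f_2+f_3.
\]
The triples $(\rho_i)$ and $(\omega_i)$ both transform as vectors. So Cartan's formula gives
\[
dK=\pm2(\iota_{\rho_2}\omega_2+\iota_{\rho_3}\omega_3).
\]
As in \cite{HKLR}, it follows that $\ii\,\partial\bar\partial K$ is a constant multiple of $\omega_1$, for the complex structure $I_1$. Write $\xi_j=(\bar t_j,\bar z_j)$. By Lemma \ref{lem rot},
\begin{equation}\label{eq K}
\Gamma_n^*K/R^2\to\sum_j(m_j,X)\bigl(2\bar t_j^{\,2}+|\bar z_j|^2\bigr).
\end{equation}
Also, $\Gamma_n^*(I_1\nabla K)/R$ converges on the $j$th factor to
\begin{equation}\label{eq IK}
\pm4\bar t_j\,v^X+2\,\epsilon_1\times\xi_j,
\end{equation}
with a universal sign. In particular, $K$ is proper and bounded below. We add a constant so that $K\ge1$. Then $\sqrt K$ is Lipschitz. The constant multiple above is positive, as one sees on the flat factor.

\subsection{Holomorphic functions}

Let $q=y^{\pm2}$ be the character by which $\U(1)$ acts on the function $z_0$. Let $\cA_j(\delta)$ be the space of $T$-invariant, $I_1$-holomorphic functions $f$ on $M_m$ of weight $q^j$, for which $fe^{-2\delta\sqrt K}\in L^2$.

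\begin{proposition}\label{prop hol}
For small $\delta>0$, the space $\cA_j=\cA_j(\delta)$ is finite-dimensional and independent of $\delta$. Set $H(q):=\sum_j\dim(\cA_j)q^j$. There is a universal choice of sign in $h=\pm\delta\eta X$ for which the operator \eqref{eq wall}, with the potential \eqref{eq b}, satisfies
\begin{equation}\label{eq Hilbert}
\ind_{\U(1)}\DD=q^{|m|/2}H(q)\ch(\Lambda W).
\end{equation}
\end{proposition}

\begin{proof}
Let $F$ be smooth with $F'>0$, such that $F'(u)=1$ for $u\le1$ and $F'(u)=u^{-1/2}$ for $u\ge2$. For $0<\tau\le1$, set
\[
\phi:=\frac{\delta^2}{\tau}F\Bigl(\frac{\tau^2K}{\delta^2}\Bigr).
\]
Up to constants, $\phi$ equals $\tau K$ where $K\le\delta^2/\tau^2$, and $2\delta\sqrt K$ near infinity. Also, $|\nabla\phi|\le C\delta$.

The parallel holomorphic volume form has weight $q^{|m|}$. So $S$ is the bundle of $(0,*)$-forms, twisted by the character $q^{|m|/2}$. With $\bar\partial_\phi=e^{-\phi}\bar\partial e^\phi$, we have
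\[
D_\phi:=\sqrt2\,(\bar\partial_\phi+\bar\partial_\phi^*)=D-\ii\,c(v_\phi),\qquad v_\phi=\pm I_1\nabla\phi.
\]
Consider a divergent sequence of points at which $K\ge\delta^2/4\tau^2$, where $\tau$ may vary with the point. By \eqref{eq K}, the limit of $v_\phi$ is \eqref{eq IK} multiplied by $\pm\beta$, for a constant $\beta$ with $c\delta\le\beta\le C\delta$. The translation term can be gauged away. So by \eqref{eq small s}, the limit operator of $D_\phi$ satisfies
\begin{equation}\label{eq vertical}
\lambda\ge c\delta\max_j|\bar t_j|.
\end{equation}

\emph{Step 1: replacing $v^h$ by $v_\phi$.} Choose the sign of $h$ to agree with the sign of the coefficient of $\bar t_jv^X$ in the limit of $v_\phi$. Consider the linear homotopy between the two fields. Along escaping sequences, the limit operators have $\lambda\ge c\eps$. Along other divergent sequences, $|\bar t_j|=1$ for some $j$, so $\lambda\ge c\delta-C\eps$ by \eqref{eq small s}. Hence for $\eps\ll\delta$, the operator $\DD$ has the same index as $\DD_\eps:=D_\phi+\eps\hat c(b)$.

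\emph{Step 2: removing the potential.} Apply Lemma \ref{lem local} to the pair of operators $\DD_\eps$ and $K^{-1/2}\cL_{\rho_1}$, now allowing $\eps=0$. If some $|\bar t_j|\ge1/2$, we use \eqref{eq vertical}.

Otherwise, some $|\bar z_j|\ge1/2$. By Lemma \ref{lem rot}, the second operator then tends to $\nabla_w$, for a parallel field $w$ whose length is bounded below. The limit of $\DD_\eps$ contains the term
\[
|w|^{-2}c(w)\bigl(\nabla_w-\ii\,\beta'\bigr),
\]
with $|\beta'|\ge c\delta$ by \eqref{eq IK}. This term anticommutes with the others. So the limit of the pair is bounded below in both cases.

On a fixed weight space of $\U(1)$, the second operator tends to zero at infinity. So on that weight space, $\DD_\eps$ is Fredholm for all small $\eps\ge0$. Furthermore, for small $\tau$, we have $\|D_\phi u\|\ge c'\|u\|$ if $u$ has this weight and is supported where $K\ge\delta^2/4\tau^2$. Here $c'>0$ is independent of $\tau$. Letting $\eps$ go to zero, we obtain, weight by weight,
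\[
\ind_{\U(1)}\DD=\ind_{\U(1)}(D_\phi)\ch(\Lambda W).
\]

\emph{Step 3: vanishing.} The operator $D_\phi^2$ preserves degrees. Let $u$ be a form of positive degree, supported where $K\le\delta^2/\tau^2$. The canonical bundle is flat, so the Bochner--Kodaira--Nakano inequality gives $\|D_\phi u\|^2\ge c\tau\|u\|^2$.

We combine this with Step 2, using a partition of unity with gradients $O(\tau/\delta)$. For all forms $u$ of positive degree and of the given weight, this yields
\[
\|D_\phi u\|^2\ge\bigl(\min(c\tau,c'^2)-C\tau^2/\delta^2\bigr)\|u\|^2.
\]
For small $\tau$, the kernel of $D_\phi$ on this weight space is therefore $e^{-\phi}\cA_j(\delta)$. This proves \eqref{eq Hilbert}.

The index of $D_\phi$ on a weight space is invariant under changes of $\tau$ and $\delta$. So the nested spaces $\cA_j(\delta)$ have equal dimensions, and hence coincide.
\end{proof}

By Lemma \ref{lem charts} and the mean value inequality, the elements of $\cA:=\bigoplus_j\cA_j$ are $O(e^{\delta\sqrt K})$ for all $\delta>0$. So $\cA$ is a graded algebra. It has no zero divisors, because $M_m$ is connected.

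\begin{lemma}\label{lem P}
The coordinates of $P$ are algebraically independent, and $P_{\alpha,l}\in\cA_l$. Furthermore, $\cA_0=\C$, and $\cA_j=0$ for $j<0$.
\end{lemma}

\begin{proof}
Algebraic independence and polynomial growth follow from \eqref{eq power} and \eqref{eq K}.

To prove holomorphicity, let $(a,\psi)$ be the diagonal part of a tangent vector, cut off inside a large ball. Up to exponentially decaying terms, its components are harmonic and $\operatorname{curl}a=\operatorname{grad}\psi$. So up to such terms, $\partial_z(\psi-\ii a_1)$ is a $t$-derivative. Apply $\Delta$, and integrate against the harmonic, $t$-independent function $z^{l+1}$. This gives
\[
\int z^l\Delta\psi=\ii\int z^l\Delta a_1.
\]
The left hand side is $2\pi\sum_\alpha dP_{\alpha,l}(a,\psi)\,\alpha^\vee$, and $I_1$ rotates the pair $(\psi,a_1)$. So the functions $P_{\alpha,l}$ are all holomorphic or all antiholomorphic. Translation by $z$ adds $k_\alpha z$ to $P_{\alpha,1}$, so they are holomorphic.

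The algebra $\cA_0$ is finite-dimensional and has no zero divisors, so it is $\C$. Let $f\in\cA_{-j}$ with $j>0$, and let $k_\alpha>0$. Then $fP_{\alpha,1}^j$ is a constant that vanishes somewhere, so $f=0$.
\end{proof}

\subsection{The Hilbert series}

\begin{lemma}\label{lem rank}
The non-equivariant index of the operator $\DD$ in Proposition \ref{prop hol} is $\pm1$.
\end{lemma}

\begin{proof}
Choose $|m|$ distinct points $\zeta_i\in\C$, of which $k_\alpha$ are labelled by $\alpha$. Let $p_\zeta\in W$ be the vector of their power sums, as in \eqref{eq power}. Near $p_\zeta$, the displacements of these points are holomorphic coordinates on $W$.

Compactify $W$ to a ball $\overline W$, by adding an endpoint to each orbit of the dilations $P_{\alpha,l}\mapsto R^lP_{\alpha,l}$. Extend the local coordinates to a continuous map $\Psi\colon\overline W\to\C^{|m|}$ whose only zero is $p_\zeta$. Set
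\[
b_n:=\frac{n\Psi(P^{(n)})}{1+n|\Psi(P^{(n)})|},\qquad P^{(n)}_{\alpha,l}:=n^{-l}P_{\alpha,l}.
\]
Both $b_n$ and \eqref{eq b} are defined by maps on $\overline W$ that have degree one on the boundary. So by \eqref{eq power}, they are homotopic through non-equivariant potentials, and give the same index.

Consider the limits of $b_n$ along a sequence of points. If $P^{(n)}$ stays away from $p_\zeta$, the limit is a constant unit vector. If $P^{(n)}\to p_\zeta$, then there are $|m|$ points $x_i$, with simple charges and with $z_i=n\zeta_i+o(n)$. The decay and the masses of the functions $\mu_\alpha$ imply that
\[
\Gamma_n^*P_{\alpha,l}=\sum_{i\text{ labelled by }\alpha}(z_i+w_i)^l+o(n^{l-1}),
\]
where $w_i$ is the coordinate $z_0$ on the $i$th factor. Hence the $i$th coordinate of $n\Psi(P^{(n)})$ is $z_i-n\zeta_i+w_i+o(1)$. If some $z_i-n\zeta_i$ diverges, the limit is again a constant unit vector. If some $t_i$ diverges, we use \eqref{eq small s}.

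So Lemma \ref{lem excision} applies, with a single sequence of gluing maps, at the points $(0,n\zeta_i)$. The limit operator is homotopic to a graded sum of operators \eqref{eq wall} on spaces $M_{\alpha^\vee}$. By Proposition \ref{prop slice}, each of these has index $\pm1$ in electric charge zero, and index zero otherwise.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm initial}.}
The polynomial ring $\C[P]\subset\cA$ has Hilbert series
\[
H_0(q)=\prod_\alpha\prod_{l=1}^{k_\alpha}(1-q^l)^{-1}.
\]
By \eqref{eq Hilbert} and Lemmas \ref{lem P} and \ref{lem rank}, $H/H_0$ is a polynomial with value $\pm1$ at $q=1$. Since $H\ge H_0$ coefficientwise, this value is $1$.

We claim that $\cA=\C[P]$. Suppose that $f\in\cA_j$ does not lie in $\C[P]$, so that $j>0$. If $1$ and $f$ were linearly independent over $\C[P]$, we would have $H\ge(1+q^j)H_0$, which is impossible. So $f=Q_1/Q_2$, for coprime homogeneous polynomials $Q_1$ and $Q_2$, where $Q_2$ has degree $j'>0$.

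If $Q\in\C[P]$ and $Qf^n\in\sum_{i<n}\C[P]f^i$, then $Q_2$ divides $Q$. Hence, coefficientwise,
\[
H\ge H_0\Bigl(1+\sum_{n\ge1}q^{nj}(1-q^{j'})\Bigr).
\]
As $q$ increases to $1$, the factor in brackets tends to $1+j'/j>1$. This contradiction proves the claim.

So $H=H_0$. Write $x_\alpha:=x^{(\alpha^\vee,0)}$. These elements commute. Reversing the sign of $h$ replaces $A_0$ by its inverse, by Proposition \ref{prop mult}. So \eqref{eq Hilbert} and Euler's identity give
\[
A_0^{\pm1}=\prod_\alpha\sum_{i\ge0}\frac{q^{i/2}x_\alpha^i}{(1-q)\cdots(1-q^i)}
=\exp\Bigl(\sum_\alpha\sum_{n\ge1}\frac{q^{n/2}x_\alpha^n}{n(1-q^n)}\Bigr).
\]
Therefore,
\[
\log A_0=\pm\sum_\alpha\sum_{n\ge1}\frac{x_\alpha^n}{n(y^n-y^{-n})}.
\]
The sign is positive by Theorem \ref{thm WC}(a), because $\Omega(\alpha^\vee,0)=1$. Lemma \ref{lem shift} now gives the values for all other slopes.
\hfill$\square$

\appendix

\section{Notation and conventions}\label{app}

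\begin{itemize}
\item The Clifford action on spinors satisfies $c(v)^2=-|v|^2$. The action on $\Lambda W$ satisfies $\hat c(b)^2=|b|^2$. Tensor products of graded spaces are graded. Spinors on a hyperk\"ahler manifold are graded by the parity of $(0,*)$-forms.
\item The symbol $\ch$ denotes the character of the even part of a graded representation of $\U(1)$, minus that of the odd part.
\item On $\R^3$, we write $\Delta=\sum_i\partial_i^2$.
\item The letters $c$ and $C$, used as scalars, denote positive constants that may change from line to line. They may depend on $G$, on a bound for $|m|$, and on a compact set containing $(X,Y)$.
\item Limits along sequences of monopoles are taken after passing to subsequences.
\end{itemize}

\begin{small}
\begin{thebibliography}{99}

\bibitem{AH} M.~Atiyah and N.~Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.

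\bibitem{Bielawski} R.~Bielawski, Asymptotic metrics for $\SU(N)$-monopoles with maximal symmetry breaking, \emph{Comm. Math. Phys.} 199 (1998), 297--325.

\bibitem{Braverman} M.~Braverman, Index theorem for equivariant Dirac operators on noncompact manifolds, \emph{$K$-Theory} 27 (2002), 61--101.

\bibitem{BMR} T.~D.~Brennan, G.~W.~Moore and A.~B.~Royston, Wall crossing from Dirac zeromodes, \emph{JHEP} 09 (2018), 038.

\bibitem{Callias} C.~Callias, Axial anomalies and index theorems on open spaces, \emph{Comm. Math. Phys.} 62 (1978), 213--234.

\bibitem{CCV} S.~Cecotti, C.~C\'ordova and C.~Vafa, Braids, walls, and mirrors, arXiv:1110.2115.

\bibitem{CV} S.~Cecotti and C.~Vafa, BPS wall crossing and topological strings, arXiv:0910.2615.

\bibitem{FKS} K.~Fritzsch, C.~Kottke and M.~Singer, Monopoles and the Sen conjecture: Part I, arXiv:1811.00601.

\bibitem{GKPY} J.~P.~Gauntlett, N.~Kim, J.~Park and P.~Yi, Monopole dynamics and BPS dyons in $N=2$ super-Yang--Mills theories, \emph{Phys. Rev. D} 61 (2000), 125012.

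\bibitem{HKLR} N.~Hitchin, A.~Karlhede, U.~Lindstr\"om and M.~Ro\v cek, Hyperk\"ahler metrics and supersymmetry, \emph{Comm. Math. Phys.} 108 (1987), 535--589.

\bibitem{HS} P.~Hochs and Y.~Song, An equivariant index for proper actions II: properties and applications, arXiv preprint, February 2016.

\bibitem{JT} A.~Jaffe and C.~H.~Taubes, \emph{Vortices and monopoles}, Birkh\"auser, 1980.

\bibitem{Jarvis} S.~Jarvis, Euclidean monopoles and rational maps, \emph{Proc. London Math. Soc.} 77 (1998), 170--192.

\bibitem{JS} D.~Joyce and Y.~Song, A theory of generalized Donaldson--Thomas invariants, \emph{Mem. Amer. Math. Soc.} 217 (2012).

\bibitem{KS} M.~Kontsevich and Y.~Soibelman, Stability structures, motivic Donaldson--Thomas invariants and cluster transformations, arXiv:0811.2435.

\bibitem{KoS} C.~Kottke and M.~Singer, Partial compactification of monopoles and metric asymptotics, \emph{Mem. Amer. Math. Soc.} 280 (2022).

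\bibitem{LS} Y.~Last and B.~Simon, The essential spectrum of Schr\"odinger, Jacobi, and CMV operators, \emph{J. Anal. Math.} 98 (2006), 183--220.

\bibitem{Mendizabal} J.~Mendizabal, A hyper-K\"ahler metric on the moduli spaces of monopoles with arbitrary symmetry breaking, \emph{Ann. Global Anal. Geom.} 66 (2024).

\bibitem{MRV1} G.~W.~Moore, A.~B.~Royston and D.~Van den Bleeken, Semiclassical framed BPS states, \emph{JHEP} 07 (2016), 071.

\bibitem{MRV2} G.~W.~Moore, A.~B.~Royston and D.~Van den Bleeken, $L^2$-kernels of Dirac-type operators on monopole moduli spaces, arXiv:1512.08923.

\bibitem{Pope} C.~N.~Pope, Axial-vector anomalies and the index theorem in charged Schwarzschild and Taub--NUT spaces, \emph{Nuclear Phys. B} 141 (1978), 432--444.

\bibitem{SY} M.~Stern and P.~Yi, Counting Yang--Mills dyons with index theorems, \emph{Phys. Rev. D} 62 (2000), 125006.

\bibitem{Taubes81} C.~H.~Taubes, The existence of multi-monopole solutions to the non-abelian, Yang--Mills--Higgs equations for arbitrary simple gauge groups, \emph{Comm. Math. Phys.} 80 (1981), 343--367.

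\bibitem{Taubes85} C.~H.~Taubes, Min-max theory for the Yang--Mills--Higgs equations, \emph{Comm. Math. Phys.} 97 (1985), 473--540.

\bibitem{Weinberg} E.~J.~Weinberg, Fundamental monopoles and multimonopole solutions for arbitrary simple gauge groups, \emph{Nuclear Phys. B} 167 (1980), 500--524.

\end{thebibliography}
\end{small}

\end{document}
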